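# Limiting absorption principle for plasma resonances in the cold limit of the collisionless Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** At a resonance the cold plasma equations have many singular solutions, and one of them is selected by a vanishing absorption. We study whether a collisionless plasma of small temperature makes the same choice. We linearize the Vlasov–Maxwell system at an inhomogeneous Maxwellian with thermal speed $h$, and let $h$ and the imaginary part $\nu$ of the frequency tend to zero together. For an unmagnetized plasma in two or three dimensions, the fields converge to the cold limiting absorption solution whenever $\nu\ge h^N$, with $N$ arbitrary. The same is true at a two-dimensional upper hybrid resonance if the density profile lets Bernstein waves escape. In both cases the conservative kinetic system absorbs energy at the cold rate, for times up to any power of $1/h$. When Bernstein waves are trapped, the cold limit is valid for $\nu\ge h^{1-\varepsilon}$, and we show that it can fail for $\nu\ll h^2$.

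**Keywords:** limiting absorption principle, hybrid resonance, resonant heating, Vlasov–Maxwell system, mode conversion

## 1. Introduction

Time-harmonic waves in a cold plasma satisfy
$$\operatorname{curl}\operatorname{curl}E-\omega^2\varepsilon(x,\omega)E=i\omega J. \tag{1.1}$$
A resonance is a hypersurface $\Sigma$ on which the longitudinal part of the tensor $\varepsilon$ vanishes and changes sign. Solutions are singular on $\Sigma$, and (1.1) alone does not determine them. The usual remedy is to add an absorption $\nu>0$ and let $\nu\to0$. The limit still loses energy at $\Sigma$, an effect known as resonant heating.

This limit was analysed in a slab by Després, Imbert-Gérard and Weder [DIW14]; see [DW16] for the time domain. Formulations of the limiting problem were proposed in [CD17, NCDC20, CKP24]. Kachanovska and Peillon [KP25] proved the limiting absorption principle for a hybrid resonance on a closed curve in two dimensions, and characterized the limit by a radiation-like condition.

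All these results are set within the cold model. In a hot plasma, however, collisions are far too weak to resolve the singularity. If $h$ is the thermal speed, a formal scaling gives a thermal layer of width $h^{2/3}$ around $\Sigma$, against a width $\nu$ for the absorption layer. For $\nu\ll h^{2/3}$ the wave is not absorbed in the layer, but converted into a short Langmuir or Bernstein wave. Since the work of Stix and Piliya, physicists have argued that the converted power equals the cold resonant heating [St65, Pi66, GP72, FKLLM75]. Their arguments rest on formal asymptotics and simulations for plane-layered plasmas.

Rigorous kinetic results address other questions. They include the conductivity operator of a homogeneous plasma [LM18], one-dimensional Landau damping near inhomogeneous equilibria [De19], and Bernstein modes in a homogeneous magnetized plasma [BW20, CDRW21]. To our knowledge, the following has not been available:

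1. a proof that kinetic solutions converge to the cold limiting absorption solution when thermal effects dominate the absorption;
2. a derivation of the cold heating rate from an energy-conserving kinetic evolution;
3. a rigorous description of a situation in which the cold prediction is wrong.

We provide all three, with no symmetry assumption on the plasma.

Several of our tools come from other settings. We use Mourre's commutator method [Mo81], which Royer [Ro10] extended to dissipative operators. Its application to operators of order zero is due to Colin de Verdière and Saint-Raymond [CS20]; see also [DZ19], and [GZ22] for viscous regularizations of such operators. The idea that trapping costs only a polynomial factor at most frequencies appears in [LSW21].

Section 2 states the problem and the results, and Section 3 collects the auxiliary results. The limiting absorption principle is proven in Section 4. Section 5 treats the time domain, and Section 6 trapped Bernstein waves.

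## 2. The problem, notation, principal results

### 2.1. The kinetic problem and its cold counterpart

#### 2.1.1. The model

The speed of light is $1$. We denote by $b$ the cyclotron frequency and by $n$ the electron density, normalized as the squared plasma frequency.

**Assumption 2.1.** Either $b=0$ and $d\in\{2,3\}$, or $b>0$ and $d=2$. The function $n\in C^\infty(\mathbb R^d)$ is positive, and equals a constant $n_\infty$ for $|x|\ge R_0$.

Let $V=-\log n$, $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$ and $d\mu=nM\,dx\,dv$. Define
$$L=v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad X_0=b(v_2\partial_{v_1}-v_1\partial_{v_2}),\qquad X_h=hL+X_0 .$$
The current operator $\Pi g=n\int vg\,M\,dv$ is bounded from $L^2(\mu)$ to $L^2(\mathbb R^d)^d$, and $\Pi^*E=v\cdot E$. The linearized Vlasov–Maxwell system, derived in Appendix A, is
$$\partial_tE=\operatorname{curl}^*B-\Pi g-J_{\rm ext},\qquad \partial_tB=-\operatorname{curl}E,\qquad \partial_tg+X_hg=\Pi^*E. \tag{2.1}$$
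Here $\operatorname{curl}^*$ is the adjoint of $\operatorname{curl}$. For $d=2$ the field $B$ is scalar.

The flow of $X_h$ is complete and preserves $\mu$, so $X_h$ is skew-adjoint. With $U=(E,B,g)\in\mathcal H=L^2\times L^2\times L^2(\mu)$, the system reads
$$\partial_tU=-iH_hU-(J_{\rm ext},0,0),$$
where $H_h$ is self-adjoint. In particular, it contains no dissipation. For $h=0$, the states with $g$ linear in $v$ form an invariant subspace, on which (2.1) is the cold plasma model.

Fix a Schwartz vector field $J$ and put $F=(J,0,0)$. For $J_{\rm ext}=e^{-izt}J$ with $\nu=\operatorname{Im}z>0$, the time-harmonic amplitude and the power delivered by the source are
$$U_h(z)=(E_h,B_h,g_h)(z)=i(H_h-z)^{-1}F,\qquad \mathcal P_h(z)=-\operatorname{Re}(E_h(z),J)=\nu\|U_h(z)\|^2. \tag{2.2}$$
Thus $1/\nu$ is the time over which the source is switched on.

#### 2.1.2. Notation

Unlabelled norms are $L^2$ norms or the corresponding operator norms. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $\hat\xi=\xi/|\xi|$, $H^{s,k}=\langle x\rangle^{-k}H^s(\mathbb R^d)$ and $\operatorname{Im}T=(T-T^*)/2i$. Constants in $\lesssim$ are independent of $h$ and $z$. The parameter $z$ always stays in a small neighbourhood of a fixed $\omega>0$.

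The class $S^{s,k}$ consists of the matrix symbols satisfying
$$|\partial_x^\alpha\partial_\xi^\beta p|\le C_{\alpha\beta}\langle\xi\rangle^{s-|\beta|}\langle x\rangle^{k-|\alpha|},$$
and $\Psi^{s,k}=\operatorname{Op}(S^{s,k})$, in the left quantization. We use the standard calculus of these operators [Hö85, §§18.4–18.6]: products, adjoints, continuity on the spaces $H^{s,k}$, and elliptic parametrices. All its estimates are uniform on bounded sets of symbols. If $a\in S^{1,1}$ is scalar and $p\in S^{0,0}$, then $i[\operatorname{Op}p,\operatorname{Op}a]$ has the symbol
$$\{p,a\}=\partial_\xi p\cdot\partial_xa-\partial_xp\cdot\partial_\xi a\quad\text{modulo }S^{-1,-1}.$$

Suppose that $p_h$ is bounded in $S^{0,0}$ and supported in $|\xi|\ge ch^{-1/2}$. Then $p_h=O(h^{k/2})$ in $S^{k,0}$ for every $k\ge0$, and the calculus gives two consequences.

* **(N1)** Let $p'_h$ be bounded in $S^{0,0}$ and vanish on $\operatorname{supp}p_h$, and let $Q_h$ be bounded in $\Psi^{0,0}$. Then $\|\operatorname{Op}(p_h)Q_h\operatorname{Op}(p_h')\|=O(h^\infty)$. The same holds with $\operatorname{Op}(p_h)^*$ in place of $\operatorname{Op}(p_h)$.
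* **(N2)** Let $t_h$ be bounded in $S^{0,0}$ and uniformly invertible on $\operatorname{supp}p_h$. Then, for all $k\ge0$,
$$\|\operatorname{Op}(p_h)u\|\le C_kh^{k/2}\big(\|\operatorname{Op}(t_h)u\|_{H^k}+\|u\|\big).$$

#### 2.1.3. A preliminary well-posedness result

The response of the electrons is described by
$$K_h(z)=\Pi(z+iX_h)^{-1}\Pi^*,\qquad K_0(z)=n(z+ib\mathsf R)^{-1},$$
where $\mathsf R(u_1,u_2)=(-u_2,u_1)$, and $b\mathsf R=0$ if $b=0$. The cold tensor in (1.1) is $\varepsilon=1-K_0(\omega)/\omega$. For $d=2$, wherever $\varepsilon$ is invertible, eliminating $E$ leads to the scalar equation for $B$ considered in [KP25].

The operator $G=(1+\operatorname{curl}^*\operatorname{curl})^{-1/2}$ is an isometry from $L^2$ onto $H(\operatorname{curl})$. Its symbol is
$$\gamma(\xi)=I-\frac{|\xi|^2I-\xi\xi^T}{\langle\xi\rangle(1+\langle\xi\rangle)}=\mathsf p+\langle\xi\rangle^{-1}(I-\mathsf p),\qquad \mathsf p=\hat\xi\hat\xi^T .$$
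Both $G$ and $\operatorname{curl}G$ belong to $\Psi^{0,0}$. Set
$$T_h(z)=z^{-1}(1-G^2)+G(K_h(z)-z)G .$$

**Lemma 2.2.** For $h\ge0$ and $\nu>0$ we have $\operatorname{Im}K_h\le0$, $\operatorname{Im}T_h\le-c\nu$ and $\|K_h\|+\|T_h^{-1}\|\lesssim\nu^{-1}$. Moreover, with $u=T_h(z)^{-1}(iGJ)$,
$$E_h=Gu,\qquad B_h=(iz)^{-1}\operatorname{curl}Gu,\qquad g_h=i(z+iX_h)^{-1}\Pi^*E_h. \tag{2.3}$$

*Proof.* The last two equations of (2.1) express $B_h$ and $g_h$ through $E_h$. The first one becomes
$$z^{-1}\operatorname{curl}^*\operatorname{curl}E_h+(K_h-z)E_h=iJ.$$
Put $E_h=Gu$ and apply $G$. The statements on $K_h$ hold because $iX_h$ is self-adjoint. They give $\operatorname{Im}T_h\le-\nu|z|^{-2}(1-G^2)-\nu G^2$. ∎

### 2.2. Principal results

Let $n_*=\omega^2-b^2$. The resonant set is $\Sigma=\{n=n_*\}$. It is the critical surface if $b=0$, and the upper hybrid resonance curve if $b>0$.

**Definition 2.3.** A frequency $\omega>b$ is *admissible* if $\omega\notin b\mathbb N$, $n_*$ is a regular value of $n$, and $n_\infty\ne\omega(\omega\pm b)$. It is *regular* if, in addition, the homogeneous cold problem has no nonzero solution in $H(\operatorname{curl})$, that is, $\ker T_0(\omega)=\{0\}$.

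At an admissible frequency, $n_\infty\neq n_*$ and $\Sigma$ is a compact smooth hypersurface. The next proposition identifies the candidate for the limit.

**Proposition 2.4 (The cold problem).**

1. The admissible frequencies that are not regular have no admissible accumulation point. If $b=0$, $n_\infty<\omega^2$ and $\{n<\omega^2\}$ is connected, then an admissible $\omega$ is regular.
2. If $\omega$ is regular, then $(E_0,B_0)(z)$ has a limit $(E^+,B^+)(\omega)$ in $H^{-1,-1}$ as $z\to\omega$ with $\operatorname{Im}z>0$. The power $\mathcal P^+(\omega)=-\operatorname{Re}(E^+,J)$ is continuous on the set of regular frequencies.

We call $(E^+,B^+)$ the *cold limiting absorption solution*. Our main result shows that the kinetic system selects it.

**Theorem 2.5 (Kinetic limiting absorption principle).** Let $\omega$ be regular and $N>0$. Assume that one of the following holds.

* **(I)** $b=0$ and $d\in\{2,3\}$; $N$ is arbitrary.
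* **(II)** $b<\omega<2b$, $x\cdot\nabla n\ge0$ on $\{n>n_*\}$, and $x\cdot\nabla n>0$ on $\Sigma$; $N$ is arbitrary.
* **(III)** $b>0$ and $N<1$.

Then, as $h\to0$ and $z\to\omega$ with $\operatorname{Im}z\ge h^N$,
$$(E_h,B_h)(z)\to(E^+,B^+)(\omega)\ \text{ in }H^{-1,-1},\qquad \mathcal P_h(z)\to\mathcal P^+(\omega).$$
The fields also converge strongly in $L^2_{\rm loc}(\mathcal U)$, where $\mathcal U=\mathbb R^d\setminus\Sigma$ in regimes (I) and (III), and $\mathcal U=\{n<n_*\}$ in regime (II).

The three regimes correspond to three mechanisms. In (I) the converted wave is Landau damped. In (II) it is an undamped Bernstein wave that escapes to infinity. In (III) it is absorbed before it can return.

Regime (I) makes no assumption on the particle orbits, which may be trapped or chaotic. Strong convergence in $\mathcal U$ gives convergence of the Poynting flux $\operatorname{Re}\int\nabla\chi\cdot(E\times\overline B)$ whenever $\nabla\chi\in C_c^\infty(\mathcal U)$. In (I) and (III), choosing $\chi=1$ near $\Sigma$ shows that the power flowing into the resonance converges to the cold one.

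The second result involves no absorption parameter.

**Theorem 2.6 (Heating without collisions).** Under the assumptions of Theorem 2.5, let $U(t)$ solve (2.1) with $J_{\rm ext}=e^{-i\omega t}J$ and $U(0)=0$. As $h\to0$ and $t\to\infty$ with $t\le h^{-N}$,
$$\frac{\|U(t)\|_{\mathcal H}^2}{2t}\to\mathcal P^+(\omega),\qquad \frac1t\int_0^te^{i\omega s}E(s)\,ds\to E^+(\omega)\ \text{ in }\mathscr S'.$$

Finally, the geometric hypothesis in (II) cannot be removed. The next result concerns a dense plasma column from which no wave can leave.

**Theorem 2.7 (Failure for trapped Bernstein waves).** Let $b>0$. Let $I\subset(b,2b)$ be a compact interval of positive length on which
$$\omega(\omega-b)<n_\infty<\omega^2-b^2<\max n .$$
Let $\nu=\nu(h)$ satisfy $h^N\le\nu$ for some $N$, and $\nu=o(h^2)$. Then, for every $J$, the function $\omega\mapsto\mathcal P_h(\omega+i\nu)$ tends to zero in measure on $I$. On the other hand, for some $J$ one has $\mathcal P^+>0$ on a subinterval of regular frequencies.

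**Remark 2.8.** We make no claim for $\nu$ smaller than every power of $h$, nor for three-dimensional magnetized plasmas. In the setting of Theorem 2.7, the range between $\nu\sim h^2$ and $\nu\sim h$ remains open.

### 2.3. A road-map to the proofs

Particle trajectories make $K_h$ nonlocal, and for general orbits we only have the bound $\|K_h\|\lesssim1/\nu$. We therefore avoid uniform estimates for $T_h$ itself.

First, we show that $K_h$ is pseudodifferential, up to $O(h^\infty)$, on a suitable region of phase space (Proposition 3.3). Outside this region we replace it by an artificial damping. The resulting operator $T^\flat$ satisfies a commutator estimate uniformly in $h$, so its solution converges to the cold one (Propositions 3.2 and 4.2).

Next, we prove that this solution is $O(h^\infty)$ wherever the operator was modified. In regime (I) this is a consequence of Landau damping, which makes $T^\flat$ elliptic at wave numbers of order $1/h$. The solution thus satisfies the true equation up to an arbitrary power of $h$, and the bound $\|T_h^{-1}\|\lesssim h^{-N}$ is enough to conclude (Proposition 4.4).

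## 3. Auxiliary results

In this section $\omega>b$ and $\omega\notin b\mathbb N$.

### 3.1. The homogeneous plasma

For $\eta\in\mathbb R^d$, define
$$D=z-v\cdot\eta+iX_0,\qquad \mathbb K(z,\eta)=\int v\,D^{-1}[v^T]\,M\,dv,\qquad m(z,\eta)=\hat\eta\cdot\mathbb K(z,\eta)\hat\eta .$$
If $b>0$, the function $\beta=-v\cdot\mathsf R\eta/b$ satisfies $X_0\beta=v\cdot\eta$. The flow of $X_0$ is a rotation of period $2\pi/b$. Hence
$$D^{-1}=e^{-i\beta}(z+iX_0)^{-1}e^{i\beta},\qquad (z+iX_0)^{-1}=\frac{-i}{1-e^{2\pi iz/b}}\int_0^{2\pi/b}e^{izt}e^{-tX_0}\,dt. \tag{3.1}$$
For $b=0$ we will use the following bound, obtained by $k+2$ integrations by parts:
$$|f^{(j)}(t)|\le\langle t\rangle^{k-j}\ \text{ for }0\le j\le k+2\quad\Longrightarrow\quad\Big|\int_0^\infty e^{izt}f(t)\,dt\Big|\le C_k. \tag{3.2}$$
It is uniform for $z$ near $\omega$ with $\operatorname{Im}z>0$.

**Lemma 3.1.** The functions $\mathbb K$ and $m$ are smooth in $(z,\eta)$ for $z$ near $\omega$, up to $\operatorname{Im}z=0$. They satisfy $\operatorname{Im}m\le0$, $n\mathbb K(z,0)=K_0(z)$ and $m(\omega,0)=\omega/n_*$. In addition:

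1. If $b=0$, then $\operatorname{Im}m(\omega,\eta)<0$ for $\eta\ne0$.
2. If $b<\omega<2b$, then $m(\omega,\eta)$ is real and
$$m(\omega,\eta)\le\frac{\omega}{n_*}\,\varpi(|\eta|^2/b^2),$$
where $\varpi$ is independent of $\omega$ and decreases strictly from $1$ to $0$. Moreover, $\eta\cdot\nabla_\eta m<0$ wherever $\eta\neq0$ and $m>0$.

*Proof.* See Appendix B. ∎

### 3.2. Stability of limiting absorption

Let $t_j$ be bounded in $S^{0,0}$ and converge pointwise to $t_\infty$. Write $T_j=\operatorname{Op}(t_j)$, including for $j=\infty$. A *characteristic sequence* is a sequence of quadruples $(j,x,\xi,e)$ along which
$$j\to\infty,\qquad|x|+|\xi|\to\infty,\qquad|e|=1,\qquad t_j(x,\xi)e\to0 .$$
If a family of sets carries no characteristic sequence, then for large $j$ the symbol $t_j$ is uniformly invertible on these sets, outside a fixed compact set.

Let $a\in S^{1,1}$ be real and scalar. Let $A$ be its Weyl quantization, and put $\mathsf C_j=i[T_j,A]$. Consider the condition
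$$\limsup\ \operatorname{Re}\big(\bar e\cdot\{t_j,a\}(x,\xi)\,e\big)>0\quad\text{along every characteristic sequence.} \tag{M}$$

**Proposition 3.2.** Assume (M). Then there are $c,C>0$ such that, for large $j$,
$$c\|u\|^2\le\operatorname{Re}(\mathsf C_ju,u)+C\|T_ju\|^2+C\|u\|^2_{H^{-1/2,-1/2}}. \tag{3.3}$$
Assume also that $T_j$ is invertible with $\operatorname{Im}T_j\le0$ for finite $j$, and that $\ker T_\infty=\{0\}$. Then $T_j^{-1}$ converges in $\mathcal L(H^{1,1},H^{-1,-1})$ to a limit that depends only on $T_\infty$ and $a$.

*Proof.* The operators $T_j$, $\mathsf C_j$ and $[\mathsf C_j,A]$ are bounded in $\Psi^{0,0}$. Since $t_j\to t_\infty$ in $S^{1,1}$, the operators $T_j$, $T_j^*$ and $\mathsf C_j$ converge on Schwartz functions, and hence strongly.

With $\mathsf N=1+|x|^2-\Delta$, we have $\|Au\|\lesssim\|\mathsf Nu\|$ and $|([A,\mathsf N]u,u)|\lesssim(\mathsf Nu,u)$. By Nelson's commutator theorem [RS75, Theorem X.37], $A$ is essentially self-adjoint on $\mathscr S$. Thus $T_j$ and $\mathsf C_j$ belong to the class $C^1(A)$ of bounded operators having a bounded commutator with $A$. This class is closed under inversion, and $[T^{-1},A]=-T^{-1}[T,A]T^{-1}$ [ABG96, §5.1].

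**Step 1. Proof of (3.3).** There is $C$ such that
$$\operatorname{Re}\{t_j,a\}+Ct_j^*t_j\ge C^{-1}\qquad\text{for }j\ge C,\ |x|+|\xi|\ge C.$$
Otherwise, letting $C\to\infty$ and using the boundedness of $\{t_j,a\}$, we would find a characteristic sequence violating (M).

Add a compactly supported symbol so that this inequality holds everywhere. Subtract $(2C)^{-1}$ and take the matrix square root $r_j$, which is bounded in $S^{0,0}$. Then
$$\operatorname{Re}\mathsf C_j+CT_j^*T_j-(2C)^{-1}=\operatorname{Op}(r_j)^*\operatorname{Op}(r_j)$$
modulo a bounded family in $\Psi^{-1,-1}$. This gives (3.3).

**Step 2. Removal of the compact term.** For each $\kappa>0$ there is $C_\kappa$ such that, for large $j$,
$$\|u\|^2_{H^{-1/2,-1/2}}\le\kappa\|u\|^2+C_\kappa\|T_ju\|^2 .$$
If not, there are unit vectors $u_j$, along a subsequence, with $T_ju_j\to0$ and $\|u_j\|^2_{H^{-1/2,-1/2}}\ge\kappa$. The embedding $L^2\subset H^{-1/2,-1/2}$ is compact, so a weak limit point is nonzero. It lies in $\ker T_\infty$, a contradiction.

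With new constants, and omitting the index $j$, we obtain
$$c\|u\|^2\le\operatorname{Re}(\mathsf Cu,u)+C\|Tu\|^2. \tag{3.4}$$
By strong convergence this also holds for $j=\infty$. Since $\operatorname{Im}T\le0$, we have
$$\|(T-T^*)u\|^2\le4\|T\|\,\|T^*u\|\,\|u\|.$$
Hence (3.4) also holds with $\|T^*u\|$ in place of $\|Tu\|$, after changing the constants.

**Step 3. A differential inequality.** Let $T_\epsilon=T-i\epsilon\mathsf C$. Then $-\operatorname{Im}(T_\epsilon u,u)\ge\epsilon\operatorname{Re}(\mathsf Cu,u)$. By (3.4), for $0<\epsilon\le\epsilon_0$ and uniformly in $j$,
$$\|u\|^2\lesssim\epsilon^{-1}|(T_\epsilon u,u)|+\|T_\epsilon u\|^2 .$$
The same holds for $T_\epsilon^*$. Thus $R_\epsilon=T_\epsilon^{-1}$ exists, and $\|R_\epsilon\|\lesssim\epsilon^{-1}$.

Take $\|f\|_{H^{1,1}}\le1$, so that $\|Af\|\lesssim1$, and set $\varphi(\epsilon)=(R_\epsilon f,f)$. The preceding inequality gives
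$$\|R_\epsilon f\|^2+\|R_\epsilon^*f\|^2\lesssim\epsilon^{-1}|\varphi|+1.$$
Also,
$$\partial_\epsilon R_\epsilon=iR_\epsilon\mathsf CR_\epsilon=[R_\epsilon,A]-i\epsilon R_\epsilon[\mathsf C,A]R_\epsilon .$$
It follows that $|\varphi'|\lesssim\epsilon^{-1/2}(1+|\varphi|)$. Gronwall's lemma, started at $\epsilon_0$, bounds $\varphi$. Therefore $|\varphi'|\lesssim\epsilon^{-1/2}$, and polarization gives
$$\|R_\epsilon-R_{\epsilon'}\|_{H^{1,1}\to H^{-1,-1}}\lesssim\epsilon^{1/2},\qquad0<\epsilon'<\epsilon\le\epsilon_0. \tag{3.5}$$

**Step 4. Passage to the limit.** For finite $j$, we have $R_{j,\epsilon'}\to T_j^{-1}$ as $\epsilon'\to0$. For $j=\infty$, (3.5) defines a limit $R_\infty$, which depends only on $T_\infty$ and $a$.

For fixed $\epsilon$, $R_{j,\epsilon}\to R_{\infty,\epsilon}$ strongly. The convergence holds in the norm of $\mathcal L(H^{1,1},L^2)$, because $H^{1,1}\subset L^2$ is compact. Together with (3.5), this gives $T_j^{-1}\to R_\infty$. ∎

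### 3.3. The structure of the kinetic response

Let $\psi\in C_c^\infty(\mathbb R^d;[0,1])$ equal $1$ on $|\eta|\le\delta$ and be supported in $|\eta|\le2\delta$. If $b=0$, choose $\chi_0,\chi\in C_c^\infty(\mathbb R^d;[0,1])$ with $\chi_0=1$ on $|x|\le R_0$ and $\chi=1$ on $\operatorname{supp}\chi_0$. If $b>0$, take $\chi_0=\chi=1$. Define
$$\rho=\chi(x)\psi(h\xi)+(1-\chi(x))\psi(h^{1/2}\xi),\qquad Z=\operatorname{Op}(\rho),$$
$$\theta=1-\chi_0(x)\psi(2h\xi)-(1-\chi_0(x))\psi(2h^{1/2}\xi).$$
These symbols are bounded in $S^{0,0}$ for $0<h\le1$. Both $1-\rho$ and $\theta$ are supported in $|\xi|\ge\delta h^{-1/2}/2$, and $\theta=1$ on $\operatorname{supp}(1-\rho)$.

**Proposition 3.3.** Let $\delta$ be small enough if $b=0$, and arbitrary if $b>0$. For each $q\in\mathbb N$ there is an operator $P=P(h,z)\in\Psi^{0,0}$ such that
$$\|K_h(z)Z-P\|\lesssim h^q/\nu,$$
and whose symbol is $n(x)\mathbb K(z,h\xi)\rho+O(h^{1/2})$ in $S^{0,0}$. If $b>0$, then also
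$$\|(z+iX_h)^{-1}\Pi^*Z\|\lesssim1+h^q/\nu. \tag{3.6}$$

*Proof.* **Step 1. Non-resonant particles.** Consider smooth row vectors $\alpha(x,v,\eta)$ with three properties: they are supported in $|\eta|\le2\delta$, they are independent of $x$ for large $|x|$, and each of their derivatives is bounded by a polynomial in $v$.

Let $\mathcal O(\alpha)=\operatorname{Op}(\alpha(x,v,h\xi))$, with $v$ as a parameter. This operator is bounded from $L^2$ to $L^2(\mu)$, uniformly in $h$, and
$$(z+iX_h)\mathcal O(\alpha)=\mathcal O(D\alpha+ihL\alpha).$$
The operator $L$ preserves this class of amplitudes. If $b>0$, so does $D^{-1}$, uniformly in $z$, by (3.1). If $b=0$, both operators preserve the subclass supported in $|v|\le2v_0$, provided $\delta\le\omega/(16v_0)$. Indeed, $|v\cdot\eta|\le\omega/4$ on such supports.

In either case put $\alpha_0=D^{-1}\alpha$ and $\alpha_{j+1}=-iD^{-1}L\alpha_j$. Then
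$$(z+iX_h)^{-1}\mathcal O(\alpha)=\sum_{j<q}h^j\mathcal O(\alpha_j)-ih^q(z+iX_h)^{-1}\mathcal O(L\alpha_{q-1}). \tag{3.7}$$
The last term has norm $O(h^q/\nu)$. The operator $\Pi\mathcal O(\alpha_j)$ has the symbol $n\int v\,\alpha_j(x,v,h\xi)M\,dv$, which is bounded in $S^{0,0}$.

For $b>0$, the choice $\alpha=v^T\psi(\eta)$ proves the proposition. From now on $b=0$.

**Step 2. The far region.** Let $Z_2=(1-\chi)\operatorname{Op}(\psi(h^{1/2}\xi))$. Apply the identity
$$(z+ihL)^{-1}=\sum_{j<2q}z^{-j-1}(-ihL)^j+z^{-2q}(z+ihL)^{-1}(-ihL)^{2q}$$
to $\Pi^*Z_2$. The operator $L^j\Pi^*$ is differential of order $j$ in $x$. Its coefficients are polynomial in $v$, and independent of $x$ for large $|x|$. The symbol of $Z_2$ is $O(h^{-j/2})$ in $S^{-j,0}$.

After applying $\Pi$, the $j$-th term is therefore $O(h^{j/2})$ in $\Psi^{0,0}$, and the remainder has norm $O(h^q/\nu)$. The term $j=0$ is $nZ_2/z$. Since $\mathbb K(z,0)=z^{-1}I$, its symbol is
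$$n\mathbb K(z,h\xi)(1-\chi)\psi(h^{1/2}\xi)+O(h^{1/2})\quad\text{in }S^{0,0}.$$

**Step 3. Fast particles starting in a bounded region.** Let $\operatorname{supp}\chi\subset\{|x|<R\}$ with $R\ge R_0$. Choose $s_1\in(0,1]$ and then $v_0$ such that
$$s_1^2\|\nabla^2V\|_\infty\le\tfrac14,\qquad v_0s_1>2R+\|\nabla V\|_\infty .$$
Let $\vartheta(v)$ be a smooth cutoff equal to $1$ for $|v|\le v_0$ and supported in $|v|\le2v_0$. Step 1 applies to $\alpha=\vartheta(v)v^T\chi(x)\psi(\eta)$. It remains to study
$$K^{\rm f}=\Pi(z+ihL)^{-1}(1-\vartheta)\Pi^*\chi=-i\int_0^\infty e^{izt}\,\Pi e^{-htL}(1-\vartheta)\Pi^*\chi\,dt .$$

Let $(x_s,v_s)$ solve $\dot x=v$, $\dot v=-\nabla V$, starting from $(y,v)$ with $|y|<R$ and $|v|\ge v_0$. Our choices give $|x_{s_1}|>R$. Outside the ball the motion is free, so the particle never returns. Thus $x_s=y+sw_s$, where
$$w_s=v-\int_0^{\min(s,s_1)}(1-\tau/s)\nabla V(x_\tau)\,d\tau .$$
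Gronwall's lemma gives $|\partial_vx_\tau|\le2\tau$ for $\tau\le s_1$. Consequently
$$|\partial_vw_s-I|\le\tfrac14\qquad\text{for all }s\ge0. \tag{3.8}$$
In particular, these trajectories have no conjugate point, even at large times.

For $s\le2s_1$, we can write $w_s=v-s\int_0^1(1-\tau)\nabla V(x_{s\tau})\,d\tau$. For $s\ge s_1$, $v_s$ is constant in $s$ and $w_s$ is affine in $1/s$. It follows that all derivatives $(\langle s\rangle\partial_s)^j\partial_{y,v}^\alpha$ of $w_s$ and $v_s$ are bounded by polynomials in $v$, uniformly in $s\ge0$.

Define
$$\Gamma(s,y,\zeta)=n(y)\chi(y)\int e^{-iw_s\cdot\zeta}\,v_sv^T(1-\vartheta(v))M(v)\,dv .$$
By (3.8) the phase is non-stationary in $v$. Repeated integration by parts gives, for all indices and all $l$,
$$|(\langle s\rangle\partial_s)^j\partial_y^\alpha\partial_\zeta^\beta\Gamma|\le C\langle\zeta\rangle^{-l}. \tag{3.9}$$
The flow preserves $\mu$, so changing variables along it yields
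$$\widehat{K^{\rm f}E}(\xi)=\int e^{-iy\cdot\xi}\kappa(h,y,h\xi)E(y)\,dy,\qquad \kappa(h,y,\eta)=-i\int_0^\infty e^{izt}\Gamma(ht,y,t\eta)\,dt .$$

Each derivative of $\kappa$ in $(h,y,\eta)$ is an integral of the same form, with integrand $t^k\Gamma_1(ht,y,t\eta)$. Here $\Gamma_1$ satisfies (3.9), and $k$ is the number of derivatives in $h$ and $\eta$. We bound it in two ranges.

* For $|\eta|\ge1$, the decay in (3.9) bounds the integral by $C|\eta|^{-1-k}$.
* For $|\eta|\le1$, use that $t\partial_t$ acts on $\Gamma_1(ht,y,t\eta)$ as $s\partial_s+\zeta\cdot\partial_\zeta$. This gives $|\partial_t^j(t^k\Gamma_1)|\lesssim\langle t\rangle^{k-j}$, uniformly for $0\le h\le1$, and (3.2) bounds the integral.

Thus $K^{\rm f}$ is the right quantization of $\kappa(h,y,h\xi)$. This symbol is bounded in $S^{0,0}$. Its $\xi$-derivatives, and its difference from $\kappa(0,y,h\xi)$, are $O(h)$ in $S^{0,0}$. The left symbol of $K^{\rm f}$ is therefore $\kappa(0,x,h\xi)+O(h)$, where
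$$\kappa(0,x,\eta)=n\chi\int\frac{vv^T(1-\vartheta)M}{z-v\cdot\eta}\,dv .$$
Compose $K^{\rm f}$ with $\operatorname{Op}(\psi(h\xi))$ on the right, and add the contributions of Steps 1 and 2. The leading symbols sum to $n\mathbb K(z,h\xi)\rho$. ∎

## 4. The limiting absorption principle

### 4.1. A comparison problem

Let $\nu\ge h^N$, and fix an integer $q\ge5N$. We choose $\delta$ according to the regime.

* In (I), $\delta$ is as in Proposition 3.3.
* In (II), $\delta$ is so large that
$$m(\omega,\eta)\max n<\omega\qquad\text{for }|\eta|\ge\delta/2. \tag{4.1}$$
This is possible by Lemma 3.1.
* In (III), $\delta$ is small, as specified below.

Define
$$K^\flat=Z^*P-i(1-Z)^*(1-Z),\qquad T^\flat=z^{-1}(1-G^2)+G(K^\flat-z)G .$$
We have $\operatorname{Im}(Z^*K_hZ)\le0$, so Proposition 3.3 gives, for small $h$,
$$\operatorname{Im}T^\flat\le-c\nu+Ch^q/\nu\le-c\nu/2. \tag{4.2}$$

The symbol of $T^\flat$ is bounded in $S^{0,0}$ and has the form
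$$t=z^{-1}(1-\gamma^2)+\gamma\big[\rho^2n\,\mathbb K(z,h\xi)-i(1-\rho)^2-z\big]\gamma+r'+r''. \tag{4.3}$$
Here $r'$ is bounded in $S^{-1,-1}$, and $r''=O(h^{1/2})$ in $S^{0,0}$. As $(h,z)\to(0,\omega)$, the symbol of $K^\flat$ converges pointwise to $K_0(\omega)$. Hence $t$ converges pointwise to the symbol of $T_0(\omega)$.

We include the cold problem by setting $\rho=1$ and $T^\flat=T_0(z)$ when $h=0$. In that case real $z$ are also allowed.

### 4.2. The key positivity estimate

Let $(h_j,z_j)\to(0,\omega)$, and consider the corresponding symbols $t$. Put
$$\mathbb M(\xi)=\omega^{-1}(|\xi|^2I-\xi\xi^T)+n_\infty\mathbb K(\omega,0)-\omega I .$$

**Lemma 4.1.** Every characteristic sequence has a subsequence of one of the following two types.

**(a)** $|x|\to\infty$, $\xi\to\xi_0$ and $\gamma(\xi)e\to e'\neq0$, with $\mathbb M(\xi_0)e'=0$. In this case
$$\bar e\cdot\{t,x\cdot\xi\}e\to2\omega^{-1}\big(|\xi_0|^2|e'|^2-|\xi_0\cdot e'|^2\big). \tag{4.4}$$

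**(b)** $|\xi|\to\infty$, $h\xi\to\eta$ with $|\eta|\le2\delta$, and $n(x)\to n_0$, with
$$n_0\,m(\omega,\eta)=\omega. \tag{4.5}$$
In this case, for $Y=-\nabla n$ or $Y=-x$,
$$\bar e\cdot\{t,Y\cdot\xi\}e=\{n(x)m(\omega,h\xi),Y\cdot\xi\}+o(1). \tag{4.6}$$

*Proof.* The remainders in (4.3), and their brackets with symbols in $S^{1,1}$, tend to zero along the sequence.

Suppose that $\xi\to\xi_0$ along a subsequence. Near the points considered, the main term of (4.3) is independent of $x$ and converges in $C^1$ to $\gamma\mathbb M\gamma$. Extracting a limit of $e$, we get $\mathbb M(\xi_0)e'=0$. The bracket with $x\cdot\xi$ is $\xi\cdot\partial_\xi$. The terms in which it falls on $\gamma$ vanish, because $\mathbb M$ is Hermitian and $\mathbb M(\xi_0)e'=0$. This gives (4.4).

Otherwise $|\xi|\to\infty$. Since $\gamma-\mathsf p$ has order $-1$ in $\xi$, up to negligible terms we have
$$t=z^{-1}(I-\mathsf p)+\tau\mathsf p,\qquad\tau=\rho^2n\,m(z,h\xi)-i(1-\rho)^2-z .$$
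Thus $(I-\mathsf p)e\to0$ and $\tau\to0$. From $\operatorname{Im}\tau\le-(1-\rho)^2$ we obtain $\rho\to1$. In particular, $|h\xi|\le2\delta$ eventually, and (4.5) follows after extraction.

Let $a=Y\cdot\xi$. Differentiating $\mathsf p^2=\mathsf p$ gives $\mathsf p\{\mathsf p,a\}\mathsf p=0$. Hence $\bar e\cdot\{t,a\}e=\{\tau,a\}+o(1)$.

Finally, $f=1-\rho$ is nonnegative and $\{\{f,a\},a\}$ is bounded. Taylor's formula along the Hamiltonian flow of $a$ gives $|\{f,a\}|^2\lesssim f\to0$. The derivatives of $\rho$ therefore do not contribute, and (4.6) follows. ∎

Let $\tau_\infty=\omega(n_\infty/n_*-1)$. This is the longitudinal entry $\hat\xi\cdot\mathbb M\hat\xi$. For $d=2$,
$$\det\mathbb M(\xi)=\frac{\tau_\infty|\xi|^2}{\omega}+\Big(\frac{n_\infty}{\omega-b}-\omega\Big)\Big(\frac{n_\infty}{\omega+b}-\omega\Big). \tag{4.7}$$
For $d=3$, the determinant is $\tau_\infty(\tau_\infty+|\xi|^2/\omega)^2$. At an admissible frequency, its zero set is thus either empty or a sphere of positive radius.

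Choose $\phi\in C_c^\infty(\mathbb R^d;\mathbb R)$ equal to $1$ near this zero set, and put
$$a(x,\xi)=\phi(\xi)\,x\cdot\xi+(1-\phi(\xi))\,Y(x)\cdot\xi,\qquad Y=\begin{cases}-\nabla n&\text{in (I) and (III)},\\-x&\text{in (II)}.\end{cases}$$
The opposite signs in (II) reflect the fact that the Bernstein wave is a backward wave.

**Proposition 4.2.** Let $\omega$ be admissible. In each regime, the operators $T^\flat$ satisfy (M) with this symbol $a$. So do the cold operators $T_0(z_j)$. For the latter, the choice $Y=-\nabla n$ works at every admissible frequency.

*Proof.* For a sequence of type (a), we have $\xi_0\neq0$ and $a=x\cdot\xi$ near $\xi_0$. The vector $e'$ is not parallel to $\xi_0$, because $\tau_\infty\ne0$. So the limit (4.4) is positive.

For a sequence of type (b), the bracket in (4.6) is
$$m|\nabla n|^2-n\,\nabla_\eta m\cdot(\nabla^2n)\,h\xi\quad\text{if }Y=-\nabla n, \tag{4.8}$$
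$$m\,x\cdot\nabla n-n\,h\xi\cdot\nabla_\eta m\quad\text{if }Y=-x. \tag{4.9}$$
If $\eta=0$, then $n_0=n_*$ by (4.5), so $x$ approaches $\Sigma$. The relevant expression has a positive lower limit. This settles the cold case. It also settles (I), where (4.5) and Lemma 3.1(1) force $\eta=0$.

In (II), suppose that $\eta\ne0$. Then $m(\omega,\eta)>0$ and $n_0>n_*$, by (4.5) and Lemma 3.1(2). The first term in (4.9) is eventually nonnegative, and the second has a positive limit.

In (III), (4.5) gives $n_0=n_*+O(\delta)$. For small $\delta$, the first term in (4.8) is bounded below by a positive constant independent of $\delta$. The second term is $O(\delta)$. We choose $\delta$ small enough for the first to dominate. ∎

### 4.3. The cold problem: proof of Proposition 2.4

**Existence of the limit.** At a regular frequency, Propositions 3.2 and 4.2 apply to $T_0(z_j)$ for every sequence $z_j\to\omega$ in the upper half-plane. The limit $R^+(\omega)$ of the inverses does not depend on the sequence. Formula (2.3) then gives the convergence of the fields. Since $z$ may approach $\omega$ arbitrarily from above, the boundary values are continuous and the convergence is locally uniform.

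**Discreteness.** Suppose that distinct $\omega_j$ tend to an admissible $\omega$, with $T_0(\omega_j)u_j=0$ and $\|u_j\|=1$. The operators $T_0(\omega_j)$ are self-adjoint and of class $C^1(A)$. The virial theorem [ABG96, Proposition 7.2.10] gives $(\mathsf C_ju_j,u_j)=0$. By (3.3), $u_j$ does not tend weakly to zero.

On the other hand, $Gu_j$ is the electric component of an eigenvector of $H_0$ with eigenvalue $\omega_j$. These eigenvectors are bounded and mutually orthogonal, so $Gu_j\rightharpoonup0$. As $G$ is self-adjoint with dense range, $u_j\rightharpoonup0$, a contradiction.

**Absence of exceptional frequencies.** Let $b=0$, and let $E\in H(\operatorname{curl})$ solve
$$\operatorname{curl}^*\operatorname{curl}E+(n-\omega^2)E=0.$$
In $\{n<\omega^2\}$, taking the divergence gives the elliptic system
$$\Delta E=-\nabla\big(E\cdot\nabla\log(\omega^2-n)\big)+(n-\omega^2)E .$$
For $|x|>R_0$ this is a Helmholtz equation with a real wave number. By Rellich's lemma, its $L^2$ solutions vanish there. Unique continuation for the inequality $|\Delta E|\le C(|E|+|\nabla E|)$ [Ar57] then gives $E=0$ on the connected set $\{n<\omega^2\}$.

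Finally, $\int|\operatorname{curl}E|^2+(n-\omega^2)|E|^2=0$, and both terms are now nonnegative. Since $\Sigma$ has measure zero, $E=0$. ∎

**Remark 4.3.** Cold collisional absorption leads to the same limit. It corresponds to
$$T=\omega^{-1}(1-G^2)+G(K_0(\omega+i\nu)-\omega)G.$$
This operator tends to $T_0(\omega)$ in $\Psi^{0,0}$ and satisfies $\operatorname{Im}T\le-c\nu G^2$. It is invertible, because $\|(T-\omega^{-1})u\|\lesssim\|Gu\|$ and likewise for $T^*$. Proposition 3.2 therefore applies to it.

### 4.4. Comparison with the kinetic solution

Let $f=iGJ\in\mathscr S$, $u=T_h(z)^{-1}f$ and $u^\flat=(T^\flat)^{-1}f$.

**Proposition 4.4.** In each regime, for $(h,z)$ close to $(0,\omega)$ with $\nu\ge h^N$,
$$\|(1-Z)Gu^\flat\|=O(h^\infty),\qquad\|u-u^\flat\|\lesssim h^{q-3N}.$$
In regime (II), this requires only $b<\omega<2b$ and (4.1).

*Proof.* By (4.2), $\|u^\flat\|\lesssim h^{-N}$. We first show that
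$$\|\operatorname{Op}(\theta)u^\flat\|=O(h^\infty). \tag{4.10}$$

*Regimes (I) and (II).* A characteristic sequence in $\operatorname{supp}\theta$ has $|\xi|\to\infty$, so it is of type (b). In (I), it would satisfy $h\xi\to0$ and $x\to\Sigma$, and thus leave $\operatorname{supp}\theta$. In (II), it would satisfy $|\eta|\ge\delta/2$, so that (4.5) contradicts (4.1). Hence $t$ is uniformly invertible on $\operatorname{supp}\theta$, and (N2) gives (4.10).

*Regime (III).* Let $\Theta_k=\operatorname{Op}(1-\psi(2^kh\xi))$, so that $\Theta_1=\operatorname{Op}(\theta)$. We have $\|[T^\flat,\Theta_k]\|\le C_kh$. By (N1), $[T^\flat,\Theta_k](1-\Theta_{k+1})=O(h^\infty)$. Also $\Theta_kf=O(h^\infty)$. Applying (4.2) to $\Theta_ku^\flat$ gives
$$\|\Theta_ku^\flat\|\le C_kh^{1-N}\|\Theta_{k+1}u^\flat\|+O(h^\infty).$$
Since $N<1$, iteration proves (4.10).

*Conclusion.* By (4.10) and (N1), both $(1-Z)Qu^\flat$ and $(1-Z^*)Qu^\flat$ are $O(h^\infty)$ for every bounded family $Q$ in $\Psi^{0,0}$. With $E^\flat=Gu^\flat$, write
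$$(K_h-K^\flat)E^\flat=K_h(1-Z)E^\flat+(K_hZ-P)E^\flat+(1-Z^*)PE^\flat+i(1-Z)^*(1-Z)E^\flat .$$
The second term is $O(h^{q-2N})$ by Proposition 3.3. The others are $O(h^\infty)$, since $\|K_h\|\lesssim h^{-N}$. It remains to apply Lemma 2.2 to
$$u-u^\flat=-T_h^{-1}G(K_h-K^\flat)E^\flat .\qquad∎$$

### 4.5. Proof of Theorem 2.5

Take any sequence $(h_j,z_j)\to(0,\omega)$ with $\operatorname{Im}z_j\ge h_j^N$. By (4.2) and Proposition 4.2, Proposition 3.2 applies to $T^\flat$. It also applies to $T_0(z_j)$, with the same $a$ and the same limiting operator $T_0(\omega)$. Hence
$$u^\flat\to R^+(\omega)f\quad\text{in }H^{-1,-1}.$$
By Proposition 4.4, $u$ has the same limit. Formulas (2.3) and (2.2) give the convergence of the fields and of the power.

Now let $\chi_1\in C_c^\infty(\mathcal U)$. Equation (4.5) has no solution with $n_0\in n(\operatorname{supp}\chi_1)$. In (I) and (II) this follows from Lemma 3.1. In (III) it holds after decreasing $\delta$, which does not change $u$.

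Thus $t$ is uniformly invertible over $\operatorname{supp}\chi_1$ for large $|\xi|$. For $Q=G$ and $Q=\operatorname{curl}G$, a parametrix gives
$$\chi_1Q=Q_1T^\flat+Q_2,$$
with $Q_1$ bounded in $\Psi^{0,0}$ and $Q_2$ bounded in $\Psi^{-2,-2}$. Therefore
$$\|\chi_1Qu^\flat\|_{H^1}\lesssim\|f\|_{H^1}+\|u^\flat\|_{H^{-1,-1}}\lesssim1 .$$
Compactness of the embedding $H^1\subset L^2_{\rm loc}$, together with Proposition 4.4, gives convergence in $L^2_{\rm loc}(\mathcal U)$. ∎

## 5. The time domain. Proof of Theorem 2.6

Let $\sigma_h$ be the spectral measure of $H_h$ associated with $F$. Let $\tilde\sigma$ be $t$ times its image under the map $\lambda\mapsto\tau=t(\lambda-\omega)$.

Fix $\zeta$ with $\operatorname{Im}\zeta>0$. Apply Theorem 2.5 with an exponent slightly larger than $N$, still below $1$ in regime (III). It gives
$$\int\operatorname{Im}\frac1{\tau-\zeta}\,d\tilde\sigma(\tau)=\mathcal P_h(\omega+\zeta/t)\to\mathcal P^+(\omega).$$

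In particular, the measures $(1+\tau^2)^{-1}\tilde\sigma$ have bounded mass. Consider their weak limit points on the compact space $\mathbb R\cup\{\infty\}$. A positive harmonic function determines its representing measure uniquely. So the only limit point is $\pi^{-1}\mathcal P^+(1+\tau^2)^{-1}d\tau$, which has no mass at infinity. Hence, for every continuous $\Phi=O(\langle\tau\rangle^{-2})$,
$$\int\Phi\,d\tilde\sigma\to\frac{\mathcal P^+(\omega)}\pi\int\Phi\,d\tau. \tag{5.1}$$

Duhamel's formula gives
$$e^{i\omega t}U(t)=-\frac{1-e^{-it(H_h-\omega)}}{i(H_h-\omega)}F .$$
Thus $\|U(t)\|^2/2t=\int2\tau^{-2}\sin^2(\tau/2)\,d\tilde\sigma$. The integrand has Lebesgue integral $\pi$, so (5.1) proves the first assertion.

For the second assertion, we compute
$$\frac1t\int_0^te^{i\omega s}U(s)\,ds-U_h(\omega+i/t)=-t\,\Phi_1\big(t(H_h-\omega)\big)F,$$
$$\Phi_1(\tau)=\frac1{i\tau}+\frac{1-e^{-i\tau}}{\tau^2}-\frac1{i(\tau-i)} .$$
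The function $\Phi_1$ is holomorphic near the closed lower half-plane and is $O(\langle\tau\rangle^{-2})$ there. Therefore $\int\Phi_1\,d\tau=0$. By (5.1) and polarization in $J$, the right-hand side tends to zero when tested against $(J',0,0)$, for any $J'\in\mathscr S$. Finally, $E_h(\omega+i/t)\to E^+$ by Theorem 2.5. ∎

## 6. Trapped Bernstein waves. Proof of Theorem 2.7

Choose $\delta$ so that (4.1) holds for all $\omega\in I$. By compactness of $I$, Proposition 4.4 holds uniformly for $z=\omega+i\nu$, $\omega\in I$.

**Step 1. The solution is controlled by a Hilbert–Schmidt operator.** Both terms in (4.7) are negative, so there is no characteristic sequence of type (a). By Lemma 3.1(2), $n_\infty m(\omega,\eta)<\omega$ for all $\eta$. Sequences of type (b) therefore have $x$ bounded, and $|\eta|<\delta/2$ by (4.1).

Hence $t$ is uniformly invertible outside $\{|x|\le R_1,\ |h\xi|\le\delta\}$, for some $R_1$. Let $\chi_1\in C_c^\infty$ equal $1$ on $|x|\le R_1$, and put $W_h=\operatorname{Op}(\chi_1(x)\psi(h\xi))$. A parametrix gives
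$$1-W_h=Q_1T^\flat+Q_2,$$
with $Q_1$ bounded in $\Psi^{0,0}$ and $Q_2$ bounded in $\Psi^{-2,-2}$. With Proposition 4.4, this yields
$$\|u\|\lesssim1+\|W_hu\|+\|u\|_{H^{-2,-2}} .$$

Since $d=2$, the operator $W_h$ has Hilbert–Schmidt norm $O(h^{-1})$, and the embedding $L^2\subset H^{-2,-2}$ is Hilbert–Schmidt. Moreover, $u=GE_h+izG\operatorname{curl}^*B_h$. So there is an operator $\mathcal W_h$ on $\mathcal H$, with values in a Hilbert space and independent of $z$, such that
$$\|u\|\lesssim1+\|\mathcal W_hU_h(z)\|,\qquad\|\mathcal W_h\|_{\rm HS}\lesssim h^{-1}.$$

By Proposition 4.4, $\|(1-Z)E_h\|\lesssim h^{q-3N}$. Formulas (2.3) and (3.6), with $q\ge5N$, give $\|g_h\|\lesssim1+\|u\|$. Consequently
$$\mathcal P_h(z)=\nu\|U_h(z)\|^2\lesssim\nu\big(1+\|\mathcal W_hU_h(z)\|^2\big). \tag{6.1}$$

**Step 2. A bound for most frequencies.** Consider the vector measure $\Delta\mapsto\mathcal W_h1_\Delta(H_h)F$. For any Borel partition $(\Delta_k)$ of $\mathbb R$, the Cauchy–Schwarz inequality gives
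$$\sum_k\|\mathcal W_h1_{\Delta_k}(H_h)F\|\le\sum_k\|\mathcal W_h1_{\Delta_k}(H_h)\|_{\rm HS}\,\|1_{\Delta_k}(H_h)F\|\le\|\mathcal W_h\|_{\rm HS}\|F\|.$$
Its total variation is thus $O(h^{-1})$.

The function $\omega\mapsto\mathcal W_hU_h(\omega+i\nu)$ is a linear combination of the Poisson regularization of this measure and of the Hilbert transform of that regularization. The Hilbert transform is of weak type $(1,1)$ on functions with values in a Hilbert space [St70, Chapter II, §5]. Therefore
$$\big|\{\omega:\ \|\mathcal W_hU_h(\omega+i\nu)\|>\ell\}\big|\lesssim\frac1{h\ell}.$$
Take $\ell=h^{-1/2}\nu^{-1/4}$. By (6.1), $\mathcal P_h(\omega+i\nu)\lesssim\nu^{1/2}/h$ outside a subset of $I$ of measure $O((\nu^{1/2}/h)^{1/2})$. Both quantities tend to zero, because $\nu=o(h^2)$.

**Step 3. The cold heating does not vanish.** By Sard's theorem and Proposition 2.4, $I$ contains an open interval $I'$ of regular frequencies. Suppose that $\mathcal P^+=0$ on $I'$ for every $J\in\mathscr S$.

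Stone's formula gives $1_{I'}(H_0)(J,0,0)=0$, first for Schwartz $J$ and then for all $J\in L^2$. So $\|U_0(z)\|\lesssim\|J\|$ as $z\to\omega\in I'$. By (2.3), $T_0(z)^{-1}G$ stays bounded.

With $\mathsf V=K_0(z)-z-z^{-1}$, we have $T_0(z)=z^{-1}+G\mathsf VG$. Hence
$$T_0(z)^{-1}=z-z\,T_0(z)^{-1}G\mathsf VG$$
also stays bounded, and $T_0(\omega)$ is bounded from below.

However, $\Sigma\neq\emptyset$. Take $x_0\in\Sigma$, a real unit vector $e$ and $0\neq\varphi\in C_c^\infty$, and set
$$u_k=k^{1/2}\varphi\big(k^{1/2}(x-x_0)\big)e^{ikx\cdot e}\,e .$$
These functions have constant norm. They satisfy $T_0(\omega)u_k\to0$, since the symbol of $T_0(\omega)$ at high frequency is
$$\omega^{-1}(I-\mathsf p)+\omega(n/n_*-1)\mathsf p.$$
This is a contradiction. Thus $\mathcal P^+(\omega)>0$ for some $J$ and some $\omega\in I'$, and by continuity on a subinterval. ∎

## Appendix A. Derivation of the model (2.1)

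Normalize the charge and the mass of the electrons to $1$, and keep the ions fixed. The distribution $\mathsf f(t,x,w)$ satisfies
$$\partial_t\mathsf f+w\cdot\nabla_x\mathsf f+(\mathsf E+w\times\mathsf B)\cdot\nabla_w\mathsf f=0,$$
coupled with Maxwell's equations. An exact stationary state is
$$\mathsf f_0=h^{-d}n(x)M(w/h),\qquad\mathsf E_0=-h^2\nabla V,\qquad\mathsf B_0=be_3 .$$
The corresponding ion density is $n+h^2\Delta V$, which is positive for small $h$.

Write $w=hv$, $\mathsf f=\mathsf f_0(1+g/h)$, $\mathsf E=\mathsf E_0+E$ and $\mathsf B=\mathsf B_0+B$. Since $\nabla_w\mathsf f_0=-v\mathsf f_0/h$, the perturbed magnetic force does not act on $\mathsf f_0$. The linearized Vlasov equation is $\partial_tg+X_hg=v\cdot E$, and the perturbed current is $\Pi g$. The divergence constraints are propagated by (2.1).

## Appendix B. Proof of Lemma 3.1

For $b>0$, the smoothness of $\mathbb K$ follows from (3.1). For $b=0$, write
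$$\mathbb K(z,\eta)=-i\int_0^\infty e^{izt}\int e^{-itv\cdot\eta}vv^TM\,dv\,dt .$$
The inner integral is a Schwartz function of $t\eta$. So (3.2) bounds every derivative in $(z,\eta)$, locally uniformly in $\eta$.

By rotation invariance, $m(z,\eta)=\mathbb K_{11}(z,|\eta|e_1)$, and $r\mapsto\mathbb K_{11}(z,re_1)$ is even. Hence $m$ is smooth in $\eta$. The sign of $\operatorname{Im}m$ follows from the self-adjointness of $v\cdot\eta-iX_0$. The values at $\eta=0$ follow from
$$(z+ib\mathsf R)^{-1}=\frac{z-ib\mathsf R}{z^2-b^2}.$$

**Proof of (1).** The Plemelj formula gives Landau's expression
$$\operatorname{Im}m(\omega,\eta)=-\sqrt{\pi/2}\;\omega^2|\eta|^{-3}e^{-\omega^2/(2|\eta|^2)}<0 .$$

**Proof of (2).** Let $\lambda=|\eta|^2/b^2$. With scalar products in $L^2(M\,dv)$, (3.1) gives
$$|\eta|^2m=\big((z+iX_0)^{-1}X_0e^{i\beta},X_0e^{i\beta}\big).$$
A Gaussian integration gives
$$(e^{-tX_0}e^{i\beta},e^{i\beta})=e^{-\lambda(1-\cos bt)}=e^{-\lambda}\sum_{k\in\mathbb Z}I_k(\lambda)e^{ikbt},$$
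where $I_k$ are the modified Bessel functions. The spectral theorem then yields Bernstein's formula [Be58]:
$$m(\omega,\eta)=\frac{e^{-\lambda}}\lambda\sum_{k\in\mathbb Z}\frac{k^2I_k(\lambda)}{\omega+kb}=\omega\,\varpi(\lambda)\Big[\frac1{n_*}-\sum_{k\ge2}\frac{k^2}{k^2b^2-\omega^2}\,\frac{I_k(\lambda)}{I_1(\lambda)}\Big].$$
Here
$$\varpi(\lambda)=\frac{2e^{-\lambda}I_1(\lambda)}\lambda=\frac2\pi\int_{-1}^1(1-y^2)^{1/2}e^{-\lambda(1-y)}\,dy .$$
Thus $\varpi(0)=1$, $\varpi'<0$ and $\varpi(\infty)=0$.

For $\omega<2b$, the coefficients of the series over $k\geq2$ are positive, which gives the upper bound on $m$. Bessel's equation implies
$$\big(\lambda(I_k'I_1-I_kI_1')\big)'=(k^2-1)I_kI_1/\lambda>0\qquad(k\ge2).$$
The differentiated quantity vanishes at $\lambda=0$, so $I_k/I_1$ is increasing. The square bracket is therefore decreasing. Wherever it is positive and $\lambda>0$, we obtain $\partial_\lambda m<0$. ∎
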